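\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathbb B}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
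\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\par\nopagebreak\smallskip}

\title{Superrigidity for families of hyperplane sections\\ with simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Carlson, Toledo, Simpson and Mégy attach projective manifolds with variations of Hodge structure to a linear system on a variety $X$ of odd dimension. For sufficiently positive linear systems, we prove that their fundamental groups are superrigid: every Zariski dense representation in an adjoint group, of any rank and on any finite cover, comes from the vanishing cohomology of a local system on $X$. We deduce that these variations are rigid whenever their coefficient system is. In this range of positivity, this answers questions of Mégy and of Eyssidieux--Mégy.

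\medskip
\noindent{\footnotesize Keywords: variations of Hodge structure, Kähler groups, superrigidity, vanishing cycles.\\
Mathematics Subject Classification: 14D05, 14D07, 14F35, 22E40, 32S30.}
\end{abstract}

\section{Introduction}\label{s1}

Margulis superrigidity describes all the local systems on an irreducible locally symmetric variety of higher rank. Little of this kind is known for other projective manifolds with a non-constant period map. This article proves a superrigidity theorem for the manifolds obtained from families of hyperplane sections.

\begin{para}\label{notations}
Let $X$ be a connected complex projective manifold of \emph{odd} dimension $n+1\geq3$, and $L$ a very ample line bundle. Put $P=|L|$, write $X_s$ for the hypersurface defined by $s\in P$, and let $U\subset P$ be the locus where $X_s$ is smooth. To a semisimple complex local system $\W$ on $X$ is attached the local system $\V_\W$ of vanishing cohomology on $U$, with fibres
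\[ \Coker\bigl(H^n(X,\W)\to H^n(X_s,\W)\bigr).\]
Since $n$ is even, the meridians of the discriminant $P\setminus U$ act on it as involutions. Its monodromy $\rho_\W$ is therefore a representation of
\[ \Gamma:=\pi_1(U)/\langle\!\langle\text{squares of meridians}\rangle\!\rangle .\]
\end{para}

Building on Carlson and Toledo \cite{CT93}, Simpson \cite{Si93} extended $\V_\W$ to a local system $\V_Y$ on a smooth branched cover $Y$ of a general plane in $P$. By letting $\W$ vary he obtained families of local systems which do not come from curves or abelian varieties by pull-back. Mégy \cite{Me} constructed such covers of general linear subspaces of dimension up to $6$, and computed the Galois invariant part of $H^k(Y,\V_Y)$ for $k\leq\dim Y$. These covers ramify to order two along the discriminant, so $\pi_1(Y)$ is a subgroup of finite index in $\Gamma$.

Two questions were left open. Mégy ends \cite{Me} by asking whether $\V_Y$ is rigid when $\W$ is. Eyssidieux and Mégy \cite[\S1.2]{EM} ask, for surfaces in $\mathbb P^3$, whether there are any representations besides those derived from the monodromy. Our main result concerns the second question, for arbitrary $X$.

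\begin{theorem}\label{main}
There is an integer $k(n)$ such that the following holds whenever $L$ is $k(n)$-jet ample. Let $\Gamma'\subset\Gamma$ have finite index, and let $\rho:\Gamma'\to H$ be a homomorphism with Zariski dense image to a complex linear algebraic group. Then there is a semisimple local system $\W$ on $X$ such that:
\begin{itemize}
\item[(i)] the Lie algebra of $H$ is perfect, and each of its composition factors as a $\Gamma'$-module is a direct summand of $(\V_\W\oplus\C)^{\otimes2}$;
\item[(ii)] if $H$ is connected, semisimple and adjoint, then $\rho=\alpha\circ\rho_\W$ for a morphism of algebraic groups $\alpha$ from the Zariski closure of $\rho_\W(\Gamma')$ to $H$.
\end{itemize}
\end{theorem}

The integer $k(n)$ does not depend on $X$, $\Gamma'$ or $H$. By (i), every finite étale cover of $Y$ has $b_1=0$. For simply connected $X$ the theorem takes the classical form.

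\begin{corollary}\label{sc}
Suppose moreover that $X$ is simply connected, and let $V$ be the fibre of $\V_\C$. On a subgroup of finite index, every semisimple representation of $\Gamma'$ is the composite of a lift of $\rho_\C$ to $\Spin(V)$ with an algebraic representation of $\Spin(V)$. If also $H^{n+1}(X,\C)=0$, for instance if $X=\mathbb P^{n+1}$, then every finite-dimensional representation of $\Gamma'$ is semisimple.
\end{corollary}

This answers the question of \cite{EM} in large degree. As for arithmetic groups, the passage to finite index and to the spin group cannot be avoided. The next theorem answers Mégy's question under the same positivity hypothesis. Here \emph{rigid} means isolated in the moduli space of local systems.

\begin{theorem}\label{rigid}
Suppose that $L$ is $k(n)$-jet ample and $\W$ is irreducible. Let $Y$ be one of the manifolds above, or a connected finite étale cover of one. Then $\V_Y$ is irreducible, there is a natural injection
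\[ H^1(Y,\End\V_Y)\hookrightarrow H^1(X,\End\W),\]
and the formal deformation space of $\V_Y$ is a closed subspace of that of $\W$. In particular, if $\W$ is rigid or cohomologically rigid, so is $\V_Y$. The two deformation spaces are equal if $H^j(X,\W)=H^j(X,\W^\vee)=0$ for $j\leq n$.
\end{theorem}

Earlier work mostly concerns the image of the monodromy, which is arithmetic for $\W=\C$ by Ebeling \cite{Eb} and Beauville \cite{Be}. This says nothing about representations that are non-trivial on the kernel. Indeed Carlson and Toledo \cite{CT99} used cyclic covers to construct representations of $\pi_1(U)$ which are large on that kernel, so the analogue of Corollary \ref{sc} fails for $\pi_1(U)$. We do not determine the kernel of $\rho_\W$ in $\Gamma$, and we use no presentation of $\Gamma$.

As in \cite{Eb,Be}, the proof starts from one exceptional singularity. For $E_{12}$, theorems of Brieskorn and Looijenga express the local analogue of $\Gamma$ through a central extension of an arithmetic group. The congruence subgroup property of that group yields new relations in every finite quotient of $\Gamma$. We propagate them to larger singularities with the help of Lönne's relations \cite{Lo}, and obtain a local superrigidity theorem. Two arguments then lead from local to global. The part of $H$ generated by the local monodromy groups is identified by a Fourier transform, in the spirit of Brylinski \cite{Bry}. The remaining quotient is shown to be finite by an induction on the distance between critical values, reminiscent of the wall-crossing of \cite{CV}, combined with a theorem of Lasell and Ramachandran \cite{LR}.

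Section \ref{s2} fixes notation and states the results we quote. Section \ref{s3} treats finite quotients of the local groups. Section \ref{s4} contains the Fourier argument, and Section \ref{s5} deals with representations whose local monodromy groups are finite. The three statements above are proved in Section \ref{s6}.

\section{Notation and reminders}\label{s2}

\begin{para}\label{convention}
The bundle $L$ is $k$-jet ample if $H^0(L)\to\bigoplus L/\m_{x_i}^{k_i}L$ is onto for distinct points $x_i$ and $\sum k_i=k+1$. Throughout, we only impose jets of bounded order at a bounded number of points, and we only use the local groups of sections with isolated singularities of bounded total Milnor number. All the bounds depend on $n$ alone, and $k(n)$ is taken large with respect to them.

The usual dimension counts (see \cite[\S3]{Me}) then apply to each linear system that we meet. Away from the imposed points, a general member is smooth, one node appears along an irreducible divisor, and two nodes or a cusp appear in codimension two. Moreover $P$ is a simultaneous versal deformation of the singularities of each section considered.
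\end{para}

\begin{para}\label{local}
The local fundamental group of $U$ at such a section $s$ is the product of groups $G_x$, one for each singular point $x$ of $X_s$. Each $G_x$ is generated by its meridians, which are conjugate. It acts on the Milnor lattice $\Lambda_x$, whose form we normalize so that vanishing cycles have square $2$. A vector $v$ of square $2$ is called a \emph{root}, and $s_v$ is its reflection. We write $\Delta_x$ for the set of vanishing cycles. For a simple singularity, $G_x$ modulo squares of meridians is the Weyl group.

If $(s',x')$ is near $(s,x)$, there is a homomorphism $G_{x'}\to G_x$ and an injection $\Lambda_{x'}\to\Lambda_x$. They respect meridians, vanishing cycles and the maps to $\Gamma$, and are surjective when the Milnor numbers agree. The same maps exist, up to conjugation in $\Gamma$, after transport in a family where the germ is analytically trivial. In either case we say that $(s,x)$ \emph{deforms to} $(s',x')$.

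A section $s$ with a singularity $\sum z_k^{a_k}$ deforms to any given $(s',x')$ once the $a_k$ are large. Indeed, move the singular point of $s$ to $x'$. Up to a scalar, $s+\varepsilon s'$ then has the same sufficient jet at $x'$ as $s'$, and the sections with that jet form an affine space.

We call $(s,x)$ \emph{large} if it deforms to $E_{12}=z_0^3+z_1^7+z_2^2+\dots+z_n^2$ and $\Lambda_x$ is non-degenerate. An example is $\sum z_k^{a_k}$ with pairwise coprime $a_k\geq7$.
\end{para}

\begin{para}\label{quoted}
We use the following results.
\begin{itemize}
\item[(a)] (Ebeling \cite{Eb}.) If $(s,x)$ deforms to $E_{12}$, then $\Delta_x$ consists of all roots $v$ with $\ip v{\Lambda_x}=\Z$. If $(s,x)$ is large, the image of $G_x$ has finite index in $O(\Lambda_x)$.
\item[(b)] (Brieskorn \cite{Bri}, Looijenga \cite{Loo}; see \cite[\S\S3--4]{HU}.) The Milnor lattice $\Lambda$ of $E_{12}$ is even unimodular of signature $(10,2)$. The monodromy group is the subgroup $O^+(\Lambda)$ of index two which preserves the period domain, and it is transitive on roots. Let $S=\C^{11}$ be the space of deformations of $E_{12}$ by terms of lower weight. Outside codimension two, the period map identifies $S$, with orbifold structure of order two along the discriminant, with the quotient by $O^+(\Lambda)$ of the punctured cone over the period domain.
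\item[(c)] (Kneser \cite{Kn}, Margulis \cite{Ma}, Raghunathan \cite{Ra}.) Let $\Lambda$ be a non-degenerate lattice containing that of $E_{12}$. Every subgroup of finite index in $\Spin(\Lambda)$ is a congruence subgroup. Every complex representation of such a subgroup agrees, on a smaller subgroup of finite index, with an algebraic representation of $\Spin(\Lambda\otimes\C)$.
\item[(d)] (Lasell--Ramachandran \cite{LR}; in this form \cite[Theorem A]{DY}.) Consider a semisimple local system on a normal projective variety, and a connected Zariski closed subset. If the monodromy is finite on the normalization of each component of this subset, it is finite on the subset.
\end{itemize}
\end{para}

\begin{para}\label{pencil}
Let $\Omega$ be a dense Zariski open subset of a projective space, and $\cN$ a connected open set containing a line. Then $\cN$ contains a general line, so $\pi_1(\cN\cap\Omega)\to\pi_1(\Omega)$ is onto by Zariski's theorem. Thus \emph{a flat section over $\cN\cap\Omega$ of a local system on $\Omega$ extends to $\Omega$}.

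Now let $\Omega$ be a Zariski open subset of a projective bundle over a smooth connected base, meeting every fibre. The image of $\pi_1$ of a general fibre of $\Omega$ is the kernel of the map from $\pi_1(\Omega)$ onto $\pi_1$ of the base \cite[Lemma 1.5]{No}. Thus \emph{the analytic continuations of a flat section over a general fibre form a local system pulled back from the base}.

Both remarks apply to local systems of sets. We regard a quotient $Q$ of $\Gamma$ as a local system of groups on $U$, with monodromy given by conjugation.
\end{para}

The next lemma lifts the classical identities for Eichler transformations.

\begin{lemma}\label{eichler}
Let $R$ be a set of roots of a lattice $\Lambda$, stable under its reflections, and $\bar R$ its image in $\Lambda/N\Lambda$, where $N\geq0$. Let $(t_v)_{v\in\bar R}$ be elements of a group $Q$ with
\begin{equation}\label{conj}
t_v^2=1,\qquad t_{-v}=t_v,\qquad t_vt_wt_v=t_{s_vw}.
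\end{equation}
Let $\Sigma\subset R$ be a finite root system. Let $\eta\in\Lambda$ and $r\in R$ be orthogonal to $\Sigma$, with $\ip\eta\eta\equiv0\bmod N$, $\ip\eta r=1$ and $\Sigma+\eta\subset\bar R$. Then $\theta(\delta):=t_\delta t_{\delta+\eta}$ extends to a homomorphism $\theta:\Z\Sigma\to Q$, and for $\delta\in\Sigma$
\begin{equation}\label{word}
t_\delta\theta(v)t_\delta=\theta(s_\delta v),\qquad
t_\delta=t_r\,\theta(\delta)\,t_r\,\theta(\delta)^{-1}\,t_r\,\theta(\delta).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{conj}, $t_{\delta+a\eta}t_{\delta+(a+1)\eta}$ does not depend on $a\in\Z$, and $\theta(-\delta)=\theta(\delta)^{-1}$. The map $s_\delta s_{\delta+\eta}$ sends $v\in\eta^\perp$ to $v-\ip v\delta\eta$. Hence the $\theta(\delta)$ commute with one another. If $\ip\delta{\delta'}=-1$, then $\theta(\delta')$ conjugates $t_\delta$ to $t_{\delta+\eta}$, so
\[\theta(\delta)=t_\delta\theta(\delta')t_\delta\theta(\delta')^{-1}=\theta(\delta+\delta')\theta(\delta')^{-1}.\]
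This gives the homomorphism and its equivariance. Finally $s_rs_\delta s_{\delta+\eta}(r)=s_r(r+\delta-\eta)=\delta-\eta$, and $t_\delta=t_{\delta-\eta}\theta(\delta)$.
\end{proof}

\section{Finite quotients of the local groups}\label{s3}

\begin{proposition}\label{csp}
Let $Q$ be a residually finite quotient of $\Gamma$. Two meridians of a local group $G_x$ whose vanishing cycles in $\Lambda_x$ agree up to sign have the same image in $Q$.
\end{proposition}

We thus obtain elements $t_\delta\in Q$, for $\delta\in\Delta_x$, which satisfy \eqref{conj}.

\begin{proof}
We may assume that $Q$ is finite and, by \ref{local}, that the singularity is $\sum z_k^{a+1}$ with $a\geq3$. We work inside the local group of $\sum z_k^{D+1}$, where $D$ is large in terms of $a$ and $n$.

\step{Step 1: generators and relations.}
Choose monic polynomials $p_0,\dots,p_n$ of degree $D+1$ with real critical values $c_{k,1}<\dots<c_{k,D}$, such that the upward vertical ray from $c_{k,j}$ gives the transposition $(j,j+1)$ of the roots of $p_k$. By Riemann's existence theorem the critical values can be moved at will. The critical points of $\sum p_k(z_k)$ are indexed by $i\in[1,D]^{n+1}$. The upward rays from the critical values define meridians $t_i$ and a basis of vanishing cycles $\delta_i$.

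When critical values of the sum cross, they belong to distinct nodes, whose meridians commute. So the $t_i$ do not depend on the $c_{k,j}$. Letting consecutive $c_{k,j}$ coalesce, we see that the $t_i$ and $\delta_i$ in a box of sides $b_0,\dots,b_n$ are those of a singularity $\sum z_k^{b_k+1}$.

Call $i\neq j$ \emph{adjacent} if $\pm(j-i)\in\{0,1\}^{n+1}$. With suitable orientations, $\ip{\delta_i}{\delta_j}$ is $1$ for adjacent indices and $0$ for other distinct indices \cite{Ga}. The following relations hold in $\Gamma$:
\begin{itemize}
\item $t_it_j=t_jt_i$ if $i,j$ are not adjacent, and $t_it_jt_i=t_jt_it_j$ if they are;
\item $t_l$ commutes with $t_it_jt_i$ if $i,j,l$ are pairwise adjacent.
\end{itemize}
They are due to Lönne \cite{Lo}. We check them for our choice of paths.

If $i,j$ are incomparable for the product order, their critical values can be made equal, so $t_i$ and $t_j$ commute. If $|i_k-j_k|\geq2$, shrink the other polynomials to monomials and let $c_{k,i_k}$ and $c_{k,j_k}$ meet in the upper half-plane. The two transpositions are disjoint, so $t_i$ and $t_j$ belong to two distinct singular points of one section and commute.

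The remaining relations take place in a box with sides at most $2$, that is, in a sum of cubics. Two variables in which the indices concerned vary together can be merged, as follows. Make the other critical values very small and consider
\[(u+v)^3-3(u+v)+(u-v)^3-3(u-v)+\lambda v^2=2u^3-6u+(\lambda+6u)v^2,\]
with $\lambda=-6\tau\sqrt{-1}$ and $\tau\geq0$. The critical values $\pm4$ stay fixed. The other two equal $-(2\tau^3+6\tau)\sqrt{-1}$ and never meet the rays from $\pm4$. For large $\tau$, adding $(\lambda+6u)v^2$ carries any given compact family of non-singular cubics in one variable fewer, with fixed leading part, to non-singular cubics. Relations therefore transfer. Merging reduces an adjacent pair to the singularity $A_2$ and a triple to $D_4$, where the relations are read in the Weyl group.

\step{Step 2: reduction modulo $N$.}
Give the indices $(2,j,1,\dots,1)$ and $(1,j,1,\dots,1)$ the numbers $2j-1$ and $2j$. In this \emph{strip}, two indices are adjacent when their numbers differ by $1$ or $2$. Let $\Lambda_j$ be spanned by $\delta_1,\dots,\delta_j$. Then $\Lambda_5$ and $\Lambda_8$ are the root lattices $D_5$ and $E_8$, and $\Lambda=\Lambda_{12}$ is the lattice of $E_{12}$.

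By \ref{quoted}(b), the group $\langle t_1,\dots,t_{12}\rangle$ is a quotient of a central extension of $O^+(\Lambda)$ by $\Z$. In this extension a reflection has only one lift of order two. We thus have elements $t_v\in Q$ for all roots $v$ of $\Lambda$, satisfying \eqref{conj}.

\emph{There is $N>0$ such that $t_v$ depends only on $v$ modulo $N$.} By \ref{quoted}(c), there is a principal congruence subgroup $K\subset\Spin(\Lambda)$ with $t_{gv}=t_v$ for $g\in K$. The roots form one orbit of $\Spin(\Lambda)$. The corresponding orbit of $\Spin(\Lambda\otimes\widehat\Z)$ is a finite union of compact orbits of the closure $\bar K$, and these are disjoint modulo some $N$. Suppose $gv\equiv v\bmod N$ with $g\in\Spin(\Lambda)$. Then $\bar Kg$ meets the stabilizer of $v$. By strong approximation for the indefinite group $\Spin(v^\perp)$, it contains an integral element of that stabilizer. So $gv\in Kv$, which proves the claim.

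Next, \emph{for $c=13,14$ there is a hyperbolic plane $H_c\subset\Lambda_8^\perp$ such that $t_c$ commutes with $t_v$ for every root $v$ of $\Lambda_8\oplus H_c$.} Put $\gamma=\delta_{11}-\delta_{12}$ if $c=13$, and $\gamma=\delta_{11}$ if $c=14$. By Step 1, $t_c$ commutes with $t_1,\dots,t_9$ and $t_\gamma$. The vector
\[\nu=\delta_1-\delta_2-\delta_3+2\delta_4-2\delta_6+\delta_7+\delta_8-\delta_9\]
spans the radical of $\Lambda_9=\Lambda_8\oplus\Z\nu$, and $\ip\nu\gamma=-1$. The reflections in $\delta_1,\dots,\delta_9$ generate the affine Weyl group of $E_8$. As $\Lambda_8$ is unimodular, one of its translations takes $\gamma$ to a root $\gamma'$ orthogonal to $\Lambda_8$. Put $H_c=\Z\nu+\Z\gamma'$. A system of simple affine roots, together with $\gamma'$, forms the diagram $E_{10}$. Its Weyl group is transitive on the roots of $\Lambda_8\oplus H_c$ \cite{Vi}, and the claim follows.

In the usual coordinates of $\Lambda_5=D_5$, take $r=(1,-1,0,0,0)$ and $\eta=(2,1,\eta_3,\eta_4,\eta_5)$ with $\eta_3^2+\eta_4^2+\eta_5^2=8N^2-5$. This is possible by the three squares theorem. Then $\ip\eta r=1$ and $\ip\eta\eta=8N^2$. If $h\in H_c$ has square $-8$, then $\delta_8+\eta+Nh$ is a root of $\Lambda_8\oplus H_c$. So Lemma \ref{eichler} applies modulo $N$ to the root system spanned by $\delta_8,\dots,\delta_{12}$, which is orthogonal to $\Lambda_5$. For $J=\{8,\dots,12\}$ and $\Lambda_J=\bigoplus_{j\in J}\Z\delta_j$, we get a homomorphism
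\[\theta:\Lambda_J\to Q,\quad\text{equivariant under the }t_j,\ j\in J.\]
The point of the construction is that $\theta(\delta_8)$ commutes with $t_{13}$ and $t_{14}$. It also commutes with every $t_c$ such that $c$ lies outside $\{1,\dots,12\}$ and is adjacent to none of these indices.

\step{Step 3: adding one index.}
Let $J\ni8$ be a connected set of indices with an equivariant homomorphism $\theta:\Lambda_J\to Q$. Let $c\notin J$ have a non-empty set $S$ of neighbours in $J$, and suppose that $t_c$ commutes with $\theta(\delta_8)$. Say that an edge of $S$ is \emph{detected} if some index of $J\setminus S$ is adjacent to exactly one of its ends. Assume:
\begin{equation}\label{cond}
J\setminus S\text{ is connected and contains }8,\text{ and the detected edges connect }S.
\end{equation}
We show that $\theta$ extends equivariantly to $J\cup\{c\}$.

The lattice $\Lambda'=\Lambda_J\cap\delta_c^\perp$ is spanned by the $\delta_j$ with $j\in J\setminus S$ and the $\delta_i-\delta_{i'}$ for detected edges $ii'$. The corresponding elements $t_j$ and $t_it_{i'}t_i$ commute with $t_c$; let $G'$ be the group they generate. The $v$ such that $\theta(v)$ commutes with $t_c$ form a $G'$-stable sublattice containing $\delta_8$. With a vector $v$, it contains each of the above roots whose product with $v$ is $\pm1$. By \eqref{cond} it contains $\Lambda'$.

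Choose adjacent indices $i\in S$ and $j\in J\setminus S$. Put $e=\theta(\delta_i)$, $e'=t_cet_c$ and $e''=t_ie't_i$. Then $e'$ commutes with $\theta(\Lambda')$. Conjugate $\theta(\delta_j)$ by both sides of $t_ct_it_c=t_it_ct_i$. Writing $t_i\theta(\delta_j)t_i$ first as $\theta(\delta_j)e^{-1}$ and then as $e^{-1}\theta(\delta_j)$, we obtain
\[e''=e'e^{-1}\quad\text{and}\quad e''=e^{-1}e'.\]
Hence $e'$ commutes with $e$, and we may extend $\theta$ by $\theta(\delta_i-\delta_c)=e'$. The extension is equivariant under $t_c$ by construction, and under $t_i$ by the formula for $e''$. For $g\in G'$ we have $ge'g^{-1}=e'\theta(g\delta_i-\delta_i)$, because $g\delta_i-\delta_i\in\Lambda'$. Since $G'$ and $t_i$ generate all the $t_l$ with $l\in J$, the extension is equivariant.

\step{Step 4: filling a box.}
First add the indices $c=13,14,\dots$ of the strip. Here $S=\{c-2,c-1\}$, and its edge is detected by $c-4$.

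Now write an index as $(p,h)$, where the \emph{level} $h$ is its second coordinate and the \emph{column} $p$ consists of the others. Order the columns $p\in[1,a]^n$ lexicographically, the first coordinate varying fastest. The first two columns form the strip. For $m\geq3$, add the indices of the $m$-th column with $10+3m\leq h\leq D-3m$, from bottom to top. None of them is adjacent to $1,\dots,12$.

Let $c=(p,h)$, and let $N_p$ be the set of earlier columns adjacent to $p$. Then $S$ consists of the $(q,h)$ and $(q,h-1)$ for $q\in N_p$, and of $(p,h-1)$ if it is already present. The earlier columns form a connected set which is not contained in $N_p$. So some earlier column $q'\notin N_p$ is adjacent to some $q_1\in N_p$. The parts of $J$ above level $h$ and below level $h-1$ are connected, and are joined through $q'$. Hence $J\setminus S$ is connected. Every edge of $S$ from $(q,h)$ to level $h-1$ is detected by $(q,h+1)$. These edges connect all of $S$ except $(p,h-1)$, because the least element of $N_p$ is adjacent to all the others. The edge from $(p,h-1)$ to $(q_1,h-1)$ is detected by $(q',h-1)$. Thus \eqref{cond} holds at each stage.

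\step{End of the proof.}
For $D$ large the final set $J$ contains a box of side $a$, which represents the given singularity. By the braid relations, each meridian of its local group is $gt_8g^{-1}$ for a word $g$ in the $t_j$, $j\in J$, and its vanishing cycle is $\pm g\delta_8$. Replacing $g$ by $gt_8$ changes this sign. The element $t_r\in\langle t_1,\dots,t_5\rangle$ commutes with $g$. So \eqref{word} expresses the meridian as a fixed word in $t_r$ and $\theta(g\delta_8)$, and it depends only on its vanishing cycle.
\end{proof}

\section{The ideal generated by the local monodromy}\label{s4}

In this section and the next, $\rho:\Gamma\to H$ is a Zariski dense representation, $\h=\Lie H$, and $Q=\rho(\Gamma)$. By Malcev's theorem $Q$ is residually finite, so Proposition \ref{csp} applies.

\subsection{Local superrigidity}

\begin{lemma}\label{iota}
For each $(s,x)$ there is a $G_x$-equivariant linear map $\iota_x:\bigwedge^2\Lambda_x\otimes\C\to\h$ with the following property: if $\eta$ is isotropic and $\delta,\delta+\eta\in\Delta_x$, then $\iota_x(\eta\wedge\delta)$ is the logarithm of the unipotent part of $t_\delta t_{\delta+\eta}$.

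If $(s,x)$ is large, $\iota_x$ is unique. Its image is then zero or a simple subalgebra of the Lie algebra of the Zariski closure of $\rho(G_x)$, and $\rho(G_x)$ is finite if $\iota_x=0$.
\end{lemma}

\begin{proof}
By \ref{local} and restriction, we may assume that $(s,x)$ is large. Identify $\bigwedge^2\Lambda_x\otimes\C$ with the orthogonal Lie algebra, so that $s_\delta s_{\delta+\eta}=\exp(\eta\wedge\delta)$. It is an irreducible $G_x$-module, which gives uniqueness.

Let $R$ be the Zariski closure of $\rho(G_x)$, and $\bar R$ its quotient by its centre. By Proposition \ref{csp}, an element acting trivially on $\Lambda_x$ has central image. So $G_x\to\bar R$ factors through the monodromy group, which is arithmetic by \ref{quoted}(a). By \ref{quoted}(c) we get an equivariant surjection of the orthogonal Lie algebra onto $\Lie\bar R$. It lifts uniquely to a homomorphism $\iota_x$ into $\Lie R$. The required formula holds modulo the centre of $R$. Both of its sides change sign under $t_\delta$, so it holds exactly.

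If $\iota_x=0$, the centre of $\rho(G_x)$ has finite index. By Schur's theorem the derived group is finite, and the abelianization has order at most $2$.
\end{proof}

\begin{para}\label{tube}
Fix $o\in X$ and pairwise coprime integers $a_0,\dots,a_n$, large in terms of $n$. Let $I$ be the ideal at $o$ generated by the monomials $z^\nu$ with $\sum\nu_k/a_k\geq1$, and let $\ell_0\subset P$ be a general pencil of sections of $L\otimes I$. All its members but $n+1$ are semi-quasi-homogeneous at $o$, hence large. The $n+1$ special members have an isolated singularity at $o$ and no other.

Cover $\ell_0$ by finitely many \emph{charts}, that is, neighbourhoods of members of $\ell_0$ of the kind used to define local groups. We arrange that no special member lies in the closure of two charts. Let $\cN$ be a thin metric tube around $\ell_0$, and $\B\subset X$ a small ball around $o$. Let $u\in\cN\cap U$, and let $\delta,\delta'$ be cycles of $X_u\cap\B$. In any chart containing $u$ we can form $\iota(\delta\wedge\delta')\in\h$, and also $t_\delta\in Q$ when $\delta$ satisfies the criterion of \ref{quoted}(a) with a cycle of $X_u\cap\B$. The results do not depend on the chart. Indeed, on an overlap both can be computed in the local group of a nearby large member of $\ell_0$, where $\iota$ is unique.

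Fix an integer $l\leq\min a_k$. For $\B$ small enough, \emph{the sections vanishing on a subscheme of $\B$ of length at most $l$ contain a line in $\cN$}. Indeed, as such subschemes approach $o$, the ideal of any limit contains $\m_o^l\supset I$, and the linear systems converge by jet ampleness. Note also that $\cN$ meets every linear subspace in a connected set.

Let $\h_0\subset\h$ be the $\Gamma$-submodule generated by the image of $\iota_o$ for a general member of $\ell_0$. It is an ideal spanned by simple subalgebras, hence perfect.
\end{para}

\subsection{Local systems generated along nodal strata}

\begin{para}
Let $k\in\{1,2\}$, and let $D_k$ be the variety of $(s,x_1,\dots,x_k)$ such that $X_s$ has nodes at the distinct points $x_i$ and is smooth elsewhere. It is open in a projective bundle over the configuration space $\Conf_kX$, whose fundamental group is $\pi_1(X)^k$. Outside codimension two, its complement consists of sections with one more node and of sections where one $x_i$ has become a cusp.

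Let $t_i$ and $\pm\delta_i$ be the meridians and vanishing cycles of the nodes. A finite-dimensional $\Gamma$-module $M$ defines a local system on $D_k$,
\[\Phi_k(M)=\Hom_{\langle t_1,\dots,t_k\rangle}(\C\delta_1\otimes\dots\otimes\C\delta_k,\;M).\]
We call a local subsystem $\Psi\subset\Phi_k(M)$ \emph{admissible} if:
\begin{itemize}
\item[(a)] near a section with one more node, its values are fixed by the new meridian;
\item[(b)] near a cusp, its values lie in the isotypic component of the reflection representation of the local group $\mathfrak S_3$.
\end{itemize}
The monodromy of such a $\Psi$ around the boundary divisors is trivial, so it comes from $\Conf_kX$.

For example, the Picard--Lefschetz formula shows that $\Phi_1(\V_\W)=\W$ and that it is admissible (see \cite[\S4]{Me}). By the hard Lefschetz theorem for semisimple local systems \cite{Si92}, $\V_\W$ is spanned by the vanishing cycles and has no invariant vector. It is therefore irreducible when $\W$ is.
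\end{para}

\begin{proposition}\label{fourier}
Suppose that $M$ is generated by the values of an admissible $\Psi\subset\Phi_k(M)$. Then there is a semisimple $\W$ such that each composition factor of $M$ is a summand of $(\V_\W\oplus\C)^{\otimes k}$. If $k=1$ and $\Psi$ is irreducible, $M$ has at most one non-trivial composition factor, counted with multiplicity.
\end{proposition}

\begin{proof}
Put $T=H^0(X,L)$ and $d=\dim T$. Let $K$ be the intermediate extension to $T$ of $M[d]$. Let $B\to\Conf_kX$ be the bundle of tuples of non-zero linear forms $\xi_i$ on the fibres $L_{x_i}$, and $b=\dim B$. On $T\times B$, with projections $p$ and $q$, consider $f=\sum\xi_i(s(x_i))$. It defines a quasi-finite map $\xi:B\to T^\vee$. Set
\[\cG=Rp_!\bigl(q^*\Psi\otimes\C_{\{\re f\geq0\}}\bigr)[d+b],\qquad
\varphi=R\Gamma_{\{\re f\geq0\}}(p^*K[b])|_{f=0}.\]
Up to the antipodal map, $\cG$ is the Fourier--Sato transform of $R\xi_!\Psi[b]$, normalized to be $t$-exact. So $\cG$ lies in perverse degrees $\leq0$. The complex $\varphi$ is the perverse sheaf of vanishing cycles of $f$. For both facts see \cite[\S10.3]{KS}.

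\step{Step 1: an adjunction.}
The complexes $R\Gamma_{\{\re f\geq0\}}(p^*K[b])$ and $\varphi$ are conic along $T$ and agree on $\{0\}\times B$. They therefore have the same image under $Rq_*$ \cite[\S3.7]{KS}. Since $p^!=p^*[2b]$, adjunction gives
\begin{equation}\label{adj}
\Hom(\cG,K)=\Hom(q^*\Psi[d],\varphi),
\end{equation}
functorially in $M$.

\step{Step 2: computation of $\varphi$.}
The support of $\varphi$ lies in the locus where $df$ vanishes along $B$. This is the vector bundle $\Sigma\to B$ of sections singular at the $x_i$, which has dimension $d$.

Near a point lying over $D_k$, the Morse lemma gives $f=\sum(c_i+q_i(z_i))$. Here $c_i$ is $\xi_i$ applied to the $i$-th critical value, and $q_i$ is a non-degenerate quadratic form. The sheaf $p^*K$ is a sum of external products of rank one sheaves in the $c_i$, with monodromy $\pm1$. By the Thom--Sebastiani theorem \cite{Mas}, $\varphi[-d]$ is a local system. Its fibre is the common $(-1)$-eigenspace of the $t_i$, taken where all $c_i<0$, tensored with the lines $H^n(\{q_i=-1\})$. Multiplication of $z_i$ by $\sqrt{-1}$ identifies these lines with the duals of the $\C\delta_i$. Thus $\varphi=\Phi_k(M)[d]$ over $D_k$, functorially in $M$.

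Near a general point of a boundary divisor, $K$ and $\varphi$ split according to the representations of the finite local group. At an additional node, the part of $\varphi$ coming from the vectors fixed by the new meridian is a shifted local system on $\Sigma$, by the same computation. At a cusp, the corresponding term of $f$ is $c+az_0+z_0^3+q(z)$. The sum of the trivial and reflection representations gives the direct image of the constant sheaf under the cover $c=-aw-w^3$. On this cover the term becomes
\[(z_0-w)(a+z_0^2+z_0w+w^2)+q(z).\]
This is a Morse--Bott function whose critical locus maps isomorphically to the corresponding factor of $\Sigma$. So the part of $\varphi$ coming from the reflection representation is also a shifted local system on $\Sigma$.

By admissibility, the inclusion $\Psi\subset\Phi_k(M)$ thus extends to a morphism $q^*\Psi[d]\to\varphi$ outside codimension two in $\Sigma$. It extends everywhere, because the local cohomology of a perverse sheaf along a set of dimension at most $d-2$ vanishes in degrees $<2-d$. By \eqref{adj} we obtain a morphism $\cG\to K$.

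\step{Step 3: surjectivity.}
Let $M'$ be the cokernel of $\mathcal H^{-d}\cG\to M$ off the discriminant, and $K'$ the intermediate extension of $M'[d]$. The composite $\cG\to K'$ factors through ${}^p\mathcal H^0\cG$, and its image is supported on the discriminant. It is therefore zero. By \eqref{adj}, $\Psi$ maps to zero in $\Phi_k(M')$. Since the values of $\Psi$ generate $M$, we get $M'=0$.

\step{Step 4: composition factors.}
For $E\subset\{1,\dots,k\}$, consider the vector bundle of forms $(\xi_i)_{i\in E}$, now allowed to vanish. The extension by zero of $\C_B$ is resolved by the constant sheaves on these bundles. A closed half-space has no cohomology with compact support. So, off the discriminant, $\cG$ is a successive extension of shifts of the complexes with stalks
\[R\Gamma_c\bigl(\{(x_i)\in\Conf_kX:\ x_i\in X_s\text{ for }i\in E\},\Psi\bigr),\]
each $E$ occurring once. For irreducible $\W$, the only non-trivial composition factor of $H^*(X_s,\W)$ is one copy of $\V_\W$. This settles the case $k=1$. For $k=2$, the composition factors of $\Psi$ have the form $\W_1\boxtimes\W_2$. Putting back the diagonal and using the Künneth formula, we find only trivial factors and summands of $\V_{\W_1}\otimes\V_{\W_2}$, $\V_{\W_i}$ and $\V_{\W_1\otimes\W_2}$.
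\end{proof}

\begin{corollary}\label{h0}
There is a semisimple $\W$ such that each composition factor of $\h_0$ is a summand of $(\V_\W\oplus\C)^{\otimes2}$.
\end{corollary}

\begin{proof}
Take general points $x_1,x_2\in\B$, and let $F$ be the fibre of $D_2$ over them. By \ref{tube}, the formula
\[v(\delta_1\otimes\delta_2)=\iota(\delta_1\wedge\delta_2)\]
defines a flat section of $\Phi_2(\h_0)$ over $F\cap\cN$. Its values generate $\h_0$. Inside $\cN$ it satisfies (b), by equivariance of $\iota$. It also satisfies (a). Either the new meridian lies in the group $G_o$ of the chart and fixes $\delta_1$ and $\delta_2$, or it commutes with $G_o$. In the second case the centre of the chart is large, and the meridian fixes the image of $\iota$ by Lemma \ref{iota}.

By \ref{pencil}, $v$ extends to $F$ and generates a local system $\Psi$ pulled back from $\Conf_2X$. The general points of each boundary divisor form a variety which maps onto $\Conf_2X$ with connected fibres. So condition (a) or (b) along that divisor defines a local subsystem of $\Psi$ on $\Conf_2X$. This subsystem contains $v$, because the divisor meets the closure of $F$ inside $\cN$. Hence $\Psi$ is admissible, and Proposition \ref{fourier} applies.
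\end{proof}

\section{Representations with finite local monodromy}\label{s5}

\begin{theorem}\label{finite}
If $\h_0=0$, then $\rho(\Gamma)$ is finite.
\end{theorem}

We first prove finiteness along a family of sections with one fixed singularity.

\begin{para}
Let $s_0$ have an ordinary point of multiplicity $7$ at $o$. Consider the affine space $\cA=s_0+H^0(L\otimes\m_o^8)\subset P$. We call the singular points other than $o$ of its members \emph{free}. Let $\cA^\circ$ be the set of members without free singularity, and $Z=\pi_1(\cA^\circ)$.

Adding a small positive multiple of a section which does not vanish at $o$ pushes compact subsets of $\cA^\circ$ into $U$. This defines a homomorphism $Z\to\Gamma$ taking meridians to meridians. The Milnor lattices at $o$ form a constant local system on $\cA$, containing the lattice of $E_{12}$. Fix in the latter a root $r$ and an isotropic vector $\eta$ with $\ip\eta r=1$. By Proposition \ref{csp}, $t_r$ is a flat section of $Q$ over $\cA^\circ$. In other words it commutes with $\rho(Z)$.
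\end{para}

\begin{lemma}\label{infinity}
Let $\{s_0+us_1+\lambda s_2\}$ be a general plane in $\cA$, with general coordinates, and let $D$ be the complement of $\cA^\circ$ in it. For every $R$, the set of $(u,\lambda,\lambda')$ with $(u,\lambda),(u,\lambda')\in D$ and $0<|\lambda-\lambda'|\leq R$ is bounded.
\end{lemma}

\begin{proof}
Let $E$ be the exceptional divisor of the blow-up $\widetilde X$ of $o$, and $F\subset E$ the smooth hypersurface given by the tangent cone of $s_0$. The pencil $s_1+cs_2$ is a Lefschetz pencil on $\widetilde X$, on $E$ and on $F$. All the critical values of these three pencils are distinct and finite. Put $\tau=1/u$ and $c=\lambda/u$. In local coordinates $(\zeta,w)$ with $E=\{\zeta=0\}$, we have $\tau s_0+s_1+cs_2=\zeta^7(\tau h+\zeta g)$, where $h|_E$ is an equation of $F$. Free singular points satisfy
\[\tau h+\zeta g=0,\qquad g+\tau h_\zeta+\zeta g_\zeta=0,\qquad \tau\,d_wh+\zeta\,d_wg=0.\]
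Let $\tau\to0$. A limit of free singular points outside $E$ is a critical point of the pencil on $\widetilde X$, and gives a single branch $c(\tau)$. At a limit in $E$ we have $g=0$, and there are two cases.

Suppose $d_wg\neq0$ at the limit. Then $\zeta$, $g$ and $h$ are $O(\tau)$. Substitute $\zeta=\tau\kappa$. At $\tau=0$ the equations become $h=g=0$ and $d_wh+\kappa\,d_wg=0$. They describe a non-degenerate critical point of the pencil on $F$, and the implicit function theorem gives a single branch $c(\tau)$.

Suppose $d_wg=0$ at the limit. The limit is then a non-degenerate critical point of the pencil on $E$, where $h$, $g_\zeta$ and $g_c$ do not vanish, and $\tau=O(\zeta^2)$. Substitute $\tau=\zeta^2\kappa$. There is a unique solution, holomorphic in $\zeta$, with $\kappa(0)=g_\zeta/h$ and $c=c_0-2\zeta g_\zeta/g_c+O(\zeta^2)$. The two values of $\lambda$ over a given $u$ differ by a quantity of order $1/\zeta$.

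Thus the difference of two distinct values of $\lambda$ always tends to infinity with $u$.
\end{proof}

The same equations show that free singular points cannot approach $o$ near a point at infinity of $\cA$ whose tangent cone at $o$ is smooth of degree $8$ and transverse to $F$.

\begin{proof}[Proof of Theorem \ref{finite}]
All the local groups that we use have finite image. Indeed, by \ref{local} some large singularity deforms both to the one considered and to the general member of $\ell_0$. Its map $\iota$ has a kernel, hence is zero, and Lemma \ref{iota} applies.

\step{Step 1: the elements $\theta_\gamma(\delta)$.}
Let $s\in\cA\cap\cN$ have a free node $y\in\B$, with vanishing cycle $\delta$. Since $\ip{\delta+\eta}r=1$, we can use \ref{tube} to define $\theta(\delta)=t_\delta t_{\delta+\eta}$. The rule $\pm\delta\mapsto\theta(\pm\delta)$ is a flat section over a connected open subset of the variety of members of $\cA$ with exactly one free singularity, a node. That variety is fibred over $X\setminus\{o\}$ by the position of the node. By \ref{tube} and \ref{pencil}, the continuations of this section depend only on the path followed by the node. For a node at any $y$, and a homotopy class $\gamma$ of paths from $\B\setminus\{o\}$ to $y$, we thus get an element $\theta_\gamma(\delta)\in Q$. These elements are all conjugate, and have a common finite order.

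Now let $s\in\cA$ have simple free singularities. Near $s$, the local system $Q$ becomes trivial on the cover defined by the Weyl group, and the general points of each mirror form a connected set. So $\theta_\gamma(\delta)$ is defined near $s$ for every root $\delta$ of every free singularity, equivariantly under the Weyl group. We claim:
\begin{itemize}
\item[(1)] for one free singularity, of type $A_1$, $A_2$, $A_3$, $D_4$ or $E_6$, the map $\theta_\gamma$ extends to a homomorphism on its root lattice and satisfies \eqref{word};
\item[(2)] for two distinct free nodes, $\theta_\gamma(\delta)$ and $\theta_{\gamma'}(\delta')$ commute for all $\gamma,\gamma'$.
\end{itemize}
Each of these strata of $\cA$ maps smoothly, with connected fibres, onto the space of positions of the free points. We can therefore move the free points back into $\B$ along $\gamma$ and $\gamma'$, and by \ref{tube} we can end at a section in $\cN$. There both assertions follow from Lemma \ref{eichler} with $N=0$.

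\step{Step 2: the local commutators are central.}
Fix $\gamma,\gamma'$ and a free singularity $E_6$. Two orthogonal roots are the vanishing cycles of two nodes of a nearby section, and the orthogonal of a root is a root lattice $A_5$. By (1) and (2), $\theta_\gamma(\delta)$ commutes with $\theta_{\gamma'}(\delta^\perp)$, and symmetrically. For roots with $\ip\delta{\delta'}=1$, the commutator
\[c(\gamma,\gamma')=\theta_\gamma(\delta)\theta_{\gamma'}(\delta')\theta_\gamma(\delta)^{-1}\theta_{\gamma'}(\delta')^{-1}\]
therefore depends only on $\delta$, and also only on $\delta'$. So it is the same for all such pairs. It is thus fixed by the Weyl group. It also commutes with each $\theta_{\gamma''}(\delta'')$ attached to this singularity, as we may take $\delta,\delta'$ orthogonal to $\delta''$. By (1), every commutator of an element $\theta_\gamma(v)$ with an element $\theta_{\gamma'}(v')$ is a power of $c(\gamma,\gamma')$. The strata $A_1$, $A_2$, $A_3$, $D_4$ are connected and have $E_6$ in their closure, so these conclusions hold along them too.

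We show that $c(\gamma,\gamma')$ commutes with $\rho(Z)$. Let $\{s+ws'\}_{w\in\C}$ be a general line of members of $\cA$ lying in the ideal $(z_1,\dots,z_n)^2+\m_y^3$ at a point $y\neq o$. Its members have at $y$ a singularity $A_2$, $A_3$ or $D_4$, and at most one other free singularity, a node. So $c(\gamma,\gamma')$ is a flat section on the part of $\cA^\circ$ near any disc $|w|\leq R$ of this line.

Replace $s'$ by $s'+\varepsilon\sigma$, with $\sigma\in H^0(L\otimes\m_o^8)$ and $\sigma(y)\neq0$. For $R$ large and $\varepsilon$ small, the members with $|w|\geq R$, including the one at infinity, are smooth near $y$. By the remark after Lemma \ref{infinity} they have no free singularity at all. This persists for a nearby general line. By Zariski's theorem, the part $|w|\leq R$ of that line carries all of $Z$, which proves the assertion.

To each meridian $t$ of $Z$, with vanishing cycle $\delta$, attach the group $\Theta_t\subset Q$ generated by the $\theta_\gamma(\delta)$ for all $\gamma$. Let $\Theta$ be generated by all the $\Theta_t$, and let $C\subset\Theta$ be generated by the $c(\gamma,\gamma')$. The group $C$ commutes with $\rho(Z)$ and with one $\Theta_t$. As all meridians are conjugate, $C$ is central in $\Theta$.

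\step{Step 3: $\Theta/C$ is abelian.}
Call a set of meridians of $Z$ a \emph{clique} if, for any two members $t,t'$, possibly equal,
\[[\Theta_t,\Theta_{t'}]\subset C\quad\text{and}\quad[\rho(t),\Theta_{t'}]\subset\Theta_tC.\]
For a clique $S$, the $\Theta_t$ with $t\in S$ generate an abelian subgroup of $\Theta/C$, which $t-1$ maps into the image of $\Theta_t$. Hence the \emph{closure} of $S$, meaning the set of conjugates of its members under $\langle S\rangle$, is again a clique. This gives the following rule.

\begin{itemize}
\item[$(*)$] Suppose that $S_0\cup S_1$ and $S_0\cup\{t'\}$ are cliques, and that each member of $S_1$ has a conjugate under $\langle S_0\rangle$ which forms a clique with $t'$. Then $S_0\cup S_1\cup\{t'\}$ is a clique.
\end{itemize}
Indeed $S_0$, $t'$ and those conjugates form a clique, whose closure contains $S_1$.

Take a plane as in Lemma \ref{infinity}. The curve $D$ is irreducible, with nodes and cusps corresponding to free singularities $2A_1$ and $A_2$. Since the coordinates are general, a vertical line $\{u=\text{const}\}$ contains at most one point where it is not transverse to $D$. Moreover, if it passes through a cusp, no tangent at its other points of $D$ is parallel to the cuspidal tangent.

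Consider straight segments $[\lambda,\lambda']$ in vertical lines, with both ends on $D$. Call a segment \emph{good} if the meridians of $D$ inside a small neighbourhood of it in the plane form a clique. This is an open condition. Segments of length zero are good by Steps 1 and 2. We claim that all segments are good.

If not, Lemma \ref{infinity} provides a bad segment $[\lambda,\lambda']$ of minimal length, lying over some $u_0$. We may assume that the vertical line is transverse to $D$ at $\lambda'$. The meridians near the segment are the closure of $S_0\cup S_1\cup\{t'\}$. Here $t'$ is the meridian at $\lambda'$, $S_1$ consists of generators of the local group at $\lambda$, and $S_0$ comes from the interior points. By minimality, $S_0\cup S_1$ and $S_0\cup\{t'\}$ are cliques.

On each branch of $D$ at $(u_0,\lambda)$, the function $\lambda(u)-\lambda'(u)$ is holomorphic, and it is non-constant by Lemma \ref{infinity}. So some nearby segment $[\lambda(u),\lambda'(u)]$ is shorter, hence good. Whichever side of the interior points it passes, it shows that $t'$ forms a clique with a conjugate under $\langle S_0\rangle$ of a local meridian of that branch. If $(u_0,\lambda)$ is a smooth point or a node, there is only one local meridian for each branch, and $(*)$ applies. At a cusp, the two values $\lambda_\pm(u)-\lambda'(u)$ have the same non-zero linear term in $u-u_0$. So both segments become shorter for the same general $u$. They give two meridians which generate the local group, and $(*)$ applies again. In all cases the segment is good, a contradiction.

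Now take a general vertical line, and order its points on $D$ by real part. The meridians in a vertical strip containing $j$ consecutive points form a clique, by induction on $j$: apply $(*)$, using the straight segment between the first and the last point. Thus all the meridians of this line form a clique. They generate $Z$, so all the meridians of $Z$ do, and $\Theta/C$ is abelian.

\step{Step 4: $\rho(Z)$ is finite.}
The group $\Theta$ is nilpotent of class at most two, and generated by elements of a fixed finite order. It has finite exponent and is linear, so it is finite by Burnside's theorem. A subgroup of finite index in $\rho(Z)$ therefore centralizes $\Theta$. It also centralizes $t_r$, hence every meridian of $Z$ by \eqref{word}. So the centre of $\rho(Z)$ has finite index, and $\rho(Z)$ is finite as in Lemma \ref{iota}.

\step{End of the proof.}
Suppose first that $H$ is reductive. Let $\ell$ be the closure of a general line of $\cA$, and $\Pi\simeq\mathbb P^3$ the span of $\ell$ and a general line of $P$. The members of $\Pi\setminus\ell$ have total Milnor number at most $3$. Those of $\ell$ have an ordinary point of multiplicity $7$ or $8$ and at most one node. So all the local monodromy groups on $\Pi$ are finite.

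By Selberg's lemma, $Q$ has a torsion-free normal subgroup of finite index. Let $\Pi'$ be the normalization of $\Pi$ in the corresponding cover of $\Pi\cap U$. The local monodromy on $\Pi'$ is trivial, so $\rho$ gives a semisimple local system on $\Pi'$. Consider an irreducible component of the preimage of $\ell$. A loop in a suitable Zariski open part of it can be pushed into the preimage of $U$, and closed up by a local path. Its monodromy then lies in a fixed conjugate of the finite set $\rho(Z)\rho(G_o)$. So the normalization of each component has finite monodromy.

By \ref{quoted}(d), a connected component of the preimage of $\ell$ has finite monodromy, and so does a neighbourhood of it. This neighbourhood contains a finite cover of a general line of $\Pi$. Such a line carries all of $\pi_1(U)$, so $\rho(\Gamma)$ is finite.

In general, the reductive case shows that the identity component of $H$ is unipotent. If it were non-trivial, a subgroup of finite index in $\Gamma$ would have a character of infinite order. The induced representation would be semisimple and infinite. Its Lie algebra being abelian, it would have $\h_0=0$, contradicting the reductive case.
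\end{proof}

\section{Superrigidity and applications}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\Gamma'=\Gamma$. The ideal $\h_0$ is perfect, so it is the Lie algebra of a closed normal subgroup $H_0$. By the formula in Lemma \ref{iota}, the maps $\iota$ of the representation $\Gamma\to H/H_0$ vanish at the general member of $\ell_0$. Theorem \ref{finite} shows that $H/H_0$ is finite. Thus $\h=\h_0$, and (i) is Corollary \ref{h0}.

For general $\Gamma'$, embed $H$ in a general linear group and induce $\rho$ to $\Gamma$. The Lie algebra of $H$ is a $\Gamma'$-equivariant quotient of the Lie algebra attached to the induced representation, and (i) follows.

If $H$ is semisimple, $\h$ is a semisimple $\Gamma'$-module. By (i), the action of $\Gamma'$ on $\h$ then extends to an algebraic representation of the Zariski closure of $\rho_\W(\Gamma')$. The image of this representation is the adjoint group of $H$, which proves (ii).
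\end{proof}

We can now show that finite covers create no new classes in degree one.

\begin{proposition}\label{covers}
If $E$ is an irreducible $\Gamma$-module with $H^1(\Gamma,E)\neq0$, then $E$ is a summand of some $(\V_{\W'}\oplus\C)^{\otimes2}$. If $M$ is $\V_\W$ or $\End\V_\W$, and $\Gamma'\subset\Gamma$ has finite index, then $H^i(\Gamma',M)=H^i(\Gamma,M)$ for $i=0,1$.
\end{proposition}

\begin{proof}
For a non-split extension of $\C$ by $E$, the unipotent radical of the Zariski closure of $\Gamma$ is $E$. The first assertion thus follows from Theorem \ref{main}(i).

By Shapiro's lemma, it remains to prove that an irreducible module $F$ with finite image and $H^i(\Gamma,M\otimes F)\neq0$, for $i=0$ or $1$, is trivial. Choose an irreducible summand $E$ of $M\otimes F$ with $H^i(\Gamma,E)\neq0$. Then $F\subset M^\vee\otimes E$, and $E$ is a summand of some $(\V_{\W'}\oplus\C)^{\otimes2}$. Restrict to the group $G_x$ of a large singularity. Each $\V_\W$ becomes a sum of copies of $\Lambda_x\otimes\C$ and of trivial modules. So $F$ embeds in a sum of tensor powers of $\Lambda_x\otimes\C$ of degree at most $4$. As $F$ has finite image, the special orthogonal group acts trivially on it. In degrees less than the rank of $\Lambda_x$, its invariants are invariant under the full orthogonal group. So a meridian acts trivially on $F$, and $F$ is trivial.
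\end{proof}

In particular $H^1(Y,\V_Y)$ equals its Galois invariant part. When $\W$ is a rational variation of Hodge structure, Mégy \cite[\S7]{Me} identified that part with $H^{n+1}(X,\W)_{prim}$, so his formula computes the whole group.

\begin{proof}[Proof of Theorem \ref{rigid}]
Write $\V=\V_\W$ and $\Gamma'=\pi_1(Y)$. By Proposition \ref{covers}, restriction from $\Gamma$ to $\Gamma'$ is bijective on $H^0$ and $H^1$ with coefficients in $\End\V$. It is injective on $H^2$ by transfer. Hence $\V_Y$ is irreducible, and $\V$ has the same formal deformations over $\Gamma'$ as over $\Gamma$.

Let $M$ be a deformation of the $\Gamma$-module $\V$ over an Artinian $\C$-algebra. On each finite local group, $M$ is a sum of copies of $\V$. So $\Phi_1(M)$ is admissible, and is a local system on $X$ deforming $\W$. This defines a morphism of deformation spaces. It is a closed immersion if it is injective on tangent spaces.

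Let $0\to\V\to M\to\V\to0$ be an extension such that $\Phi_1(M)$ splits. Let $\Psi\simeq\W$ be the image of a splitting, and $M'\subset M$ the submodule generated by its values. All composition factors of $M'$ are isomorphic to $\V$, and by Proposition \ref{fourier} there is only one. As $M'$ maps onto the quotient $\V$, the extension splits.

Finally, suppose that $\W$ and $\W^\vee$ have no cohomology in degrees $\leq n$. By the weak Lefschetz theorem and duality, $H^j(X_s,\W)$ vanishes for $j\neq n$ and is the fibre of $\V$ for $j=n$. For a deformation $\widetilde\W$ of $\W$, the groups $H^n(X_s,\widetilde\W)$ then form a flat deformation of $\V$, which $\Phi_1$ sends back to $\widetilde\W$. So the closed immersion is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sc}]
Every $\W$ is now trivial. The group $\rho_\C(\Gamma)$ is infinite, hence Zariski dense in $O(V)$ \cite[4.4.1]{De}. Its preimage in the spin group is residually finite, so $\rho_\C$ lifts to $\Spin(V)$ on a subgroup of finite index.

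Let $\rho$ be semisimple. After shrinking $\Gamma'$, its Zariski closure $H$ is connected, and it is semisimple by Theorem \ref{main}(i). By (ii), the projection of $\rho$ to the adjoint group comes from a morphism defined on $SO(V)$. This lifts to a morphism $\Spin(V)\to H$. The resulting representation differs from $\rho$ by a homomorphism to the finite centre of $H$, which proves the first assertion.

Suppose that $H^{n+1}(X,\C)=0$. Then $H^1(\Gamma,V)=0$ by \cite[\S7]{Me}, $H^1(\Gamma,V\otimes V)=0$ by Theorem \ref{rigid}, and $H^1(\Gamma,\C)=0$. By Proposition \ref{covers}, $H^1(\Gamma,E)=0$ for every irreducible $E$, hence for every finite-dimensional $E$. Shapiro's lemma gives the same for $\Gamma'$, so all its representations are semisimple.
\end{proof}

\begin{remark}
We have not tried to optimize $k(n)$, which is much larger than the jet ampleness needed to construct $Y$. The proof also leaves the finite quotients of $\Gamma$ undetermined. Proposition \ref{csp} suggests that, up to central extensions, they all come from the vanishing homology of finite covers of $X$ with finite coefficients.
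\end{remark}

\end{document}
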